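# Short Kloosterman sums to powerful moduli: a Burgess bound and a sub-Weyl estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that incomplete Kloosterman sums to any square-full modulus $q$ have a power saving on every interval of length $q^{1/4+\varepsilon}$. Modulo $p^k$, the length may be as small as $p^{1-1/k+\varepsilon}$. The proof combines a shift by matrices of rank one modulo the radical of $q$ with the polynomial method, applied to jets of algebraic functions. As an application, we obtain a sub-Weyl bound for Dirichlet $L$-functions whose conductor is the cube of an odd integer without a dominant prime factor.

## 1. Introduction

### 1.1. Presentation of the results

Let $c$ be coprime to $q$, and let $I$ be a set of $N$ consecutive integers. A classical problem is to find cancellation in the incomplete Kloosterman sum
$$\sum_{n\in I,\ (n,q)=1}e_q(c\bar n),\qquad e_q(x)=e^{2\pi ix/q},$$
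with $N$ as small as possible. Completion and Weil's bound give a power saving in the Pólya–Vinogradov range $N\ge q^{1/2+\varepsilon}$, and Hooley [Ho] conjectured square-root cancellation for much shorter sums. For Dirichlet characters to cube-free moduli, Burgess [Bu] reached $N\ge q^{1/4+\varepsilon}$.

Two kinds of methods go below $q^{1/2}$. Those of Karatsuba [Ka] and Bourgain–Garaev [BG] treat very short intervals starting at the origin, but save only logarithms. The $q$-analogue of van der Corput's method (see [HB2, CGZ]) and Postnikov's method [Po] (see Korolev [Kor]) save a power. However, they work in progressions modulo a divisor of $q$, which must be smaller than $N$. For $q=p^k$ they give nothing when $N<p$. In particular, to our knowledge, no power saving below the Pólya–Vinogradov range has been published for $q=p^2$.

Recall that $q$ is *$k$-full* if $p^k\mid q$ for every prime $p\mid q$, and *square-full* if it is $2$-full. We write $S(m,n;q)$ for the complete Kloosterman sum.

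**Theorem 1.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that, if $q$ is square-full, $(c,q)=1$ and $N\ge q^{1/4+\varepsilon}$, then*
$$\sum_{n\in I,\ (n,q)=1}e_q(c\bar n)\ll_\varepsilon Nq^{-\delta}.$$
*If $q$ is also odd, then $\sum_{n\in I}S(cn,1;q)\ll_\varepsilon Nq^{1/2-\delta}$.*

Both estimates are cases of a more general one. Fix an integer $\ell\ne0,1$. For $q$ coprime to $\ell$, a *monomial kernel* modulo $q$ is a function
$$K(n)=\sum_{y\in(\mathbf Z/q)^\times,\ y^\ell=cn}\chi(y)e_q(y),$$
where $(c,q)=1$ and $\chi$ is a character modulo the radical $\operatorname{rad}(q)$. Theorem 1.1 concerns $\ell=-1$ and $\ell=2$.

**Theorem 1.2.** *Let $k\ge2$ and $\varepsilon>0$. There is $\delta=\delta(\ell,k,\varepsilon)>0$ with the following property. Let $K$ be a monomial kernel modulo $q$, and let $g$ be a function bounded by $1$ with period $q_0\le q^\delta$. Then*
$$\sum_{n\in I}g(n)K(n)\ll_{\ell,k,\varepsilon}Nq^{-\delta}\tag{1.1}$$
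*in each of the following cases:*

1. *$q$ is $k$-full and $N\ge q^\varepsilon\max\bigl(\operatorname{rad}(q)^{1-1/k},\,q^{k/(k+1)^2}\bigr)$;*
2. *the product of the primes with $1\le v_p(q)\le k$ is at least $q^\varepsilon$, and $N\ge q^\varepsilon\operatorname{rad}(q)^{1-1/k}$.*

Thus $N\ge q^{(k-1)/k^2+\varepsilon}$ suffices for all $k$-full moduli. For all cube-free moduli, $N\ge q^\varepsilon\operatorname{rad}(q)^{1/2}$ suffices.

With two variables we can go slightly below $q^{1/4}$ in each, unless $q$ is essentially the square of a prime.

**Theorem 1.3.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $q$ be odd and square-full, with no prime factor above $q^{1/2-\varepsilon}$, and let $(c,q)=1$. Let $g(m,n)$ be bounded by $1$, with period $q_0\le q^\delta$ in both variables. Then, for all $M,N\ge1$,*
$$\sum_{m\le M}\sum_{n\le N}g(m,n)S(cm,n;q)\ll_\varepsilon q^{1/2-\delta}\bigl(MN+q^{1/2}\bigr).$$

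### 1.2. An application to Dirichlet $L$-functions

The Weyl bound $L(\frac12,\chi)\ll q^{1/6+\varepsilon}$ was proved by Heath-Brown [HB1] for suitably factorable conductors, including cubes, and by Petrow and Young [PY] in general. Smaller exponents were obtained by Milićević [Mi] for high prime powers and by Irving [Ir] for smooth squarefree conductors. In both works, all prime factors are small powers of $q$.

**Theorem 1.4.** *For every $\varepsilon>0$ there is $\delta>0$ such that, if $r$ is odd and has no prime factor above $r^{1-\varepsilon}$, then every primitive character $\chi$ modulo $q=r^3$ satisfies*
$$L(\tfrac12,\chi)\ll_\varepsilon q^{1/6-\delta}.$$

For instance, $r$ may be a product of two primes of the same size.

**Remark 1.5.** Our argument does not prove Theorem 1.4 for prime $r$, and Theorem 1.2 gives no new range for squarefree $q$. The exponents $\delta$ are effective but very small.

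### 1.3. Principle of the method

Suppose that $q=p^2$, and put $\alpha=1/\ell$. We begin with the shift by products of Vinogradov, Burgess and Karatsuba (see [FI, FM]), which we apply twice. This replaces $n$ by $(1,a)X(1,b)^T$, where $a,b$ are very short variables and $X$ is an integral matrix of rank one modulo $p$. Such matrices are plentiful once $N>p^{1/2+\varepsilon}$.

Write $X\equiv x(1,\zeta)^T(1,\xi)\pmod p$. A $p$-adic expansion turns the phase into a pairing, on groups of order $p^3$, between the first-order jets of $(1+a\zeta)^\alpha$ and $(1+b\xi)^\alpha$. As in Vinogradov's method, Hölder's inequality replaces single jets by sums of $h$ jets. It is then enough that these sums be spread over substantially more than $p^{3/2}$ values.

We show that, for most $\xi$, they are spread over nearly $p^2$ values, already modulo $p$. Otherwise, interpolation would give one differential equation of degree less than $p$ satisfied by many of the functions $\sum_{i\le h}(1+b_i\xi)^\alpha$. This use of Dvir's polynomial method [Dv] is that of Kopparty [Kop] for multiplicity codes and of Ellenberg, Solymosi and Zahl [ESZ] for tangencies of curves.

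The tuples $(b_i)$ that solve such an equation lie in varieties whose codimension grows with $h$. As in the stratification arguments of Xu [Xu] and of Kowalski, Michel and Sawin [KMS], this makes them negligible, even though the $b_i$ are very small.

### Notation

We fix $\ell$ and put $\alpha=1/\ell$. The symbol $\mathbf E$ denotes an average. Intervals of summation consist of integers, and vectors are rows with the sup norm. For a multi-index $\nu$, we put $|\nu|=\sum\nu_i$. Implied constants may depend on $\ell$ and on all fixed parameters, and moduli are assumed large. We use the divisor bound freely. In particular, $|K(n)|\le|\ell|^{\omega(q)}=q^{o(1)}$.

## 2. Preliminaries

**Kloosterman sums.** We use twisted multiplicativity, the bound $S(m,n;q)\ll(m,n,q)^{1/2}q^{1/2+o(1)}$, and the Selberg–Kuznetsov identity
$$S(m,n;q)=\sum_{t\mid(m,n,q)}t\,S(mn/t^2,1;q/t).$$
For odd square-full $q$, Salié's evaluation [IK, §12.3] gives
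$$S(n,1;q)=\epsilon_q\,q^{1/2}\sum_{y^2\equiv n\ (q)}\Bigl(\frac yq\Bigr)e_q(2y),\qquad|\epsilon_q|=1.$$
Hence $q^{-1/2}S(cn,1;q)$ is a monomial kernel with $\ell=2$, up to a constant of modulus one. So Theorem 1.2(1) with $k=2$ implies Theorem 1.1.

**Roots.** Let $p\nmid\ell$. Choose representatives $\Gamma_p$ for $\mathbf Z_p^\times$ modulo $\ell$-th powers. Choose also an $\ell$-th root $u^\alpha$ of each $\ell$-th power $u\in\mathbf Z_p^\times$, in such a way that $(u(1+pt))^\alpha=u^\alpha(1+pt)^\alpha$, where the last factor is the binomial series.

We extend these choices componentwise to $R=\prod_{p\mid q}\mathbf Z_p$, and put $\Gamma=\prod_{p\mid q}\Gamma_p$. Let $x,u,v\in R^\times$ and $t\in\operatorname{rad}(q)R$. If $\gamma',\gamma\in\Gamma$ are such that $\gamma'u$ and $\gamma v$ are $\ell$-th powers, then
$$K\bigl(xuv(1+t)\bigr)=\sum_{\lambda^\ell=cx/(\gamma\gamma')}\chi\bigl(\lambda(\gamma'u)^\alpha(\gamma v)^\alpha\bigr)\,e_q\bigl(\lambda(\gamma'u)^\alpha(\gamma v)^\alpha(1+t)^\alpha\bigr).\tag{2.1}$$
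For given $x$ there are $q^{o(1)}$ triples $(\gamma,\gamma',\lambda)$.

**Lattices.** We need two standard facts [Ca] about a lattice $\Lambda\subset\mathbf R^k$.

- If all nonzero vectors of the dual lattice have norm at least $1/W$, then $\Lambda$ has a basis of vectors of norm $O(W)$.
- If $\Lambda$ has such a basis, then a box of volume $V$ with sides at least $W$ contains $O(V/\det\Lambda)$ points of $\Lambda$.

We call $\mathbf x\in\mathbf Z^k$ *primitive modulo $\rho$* if no prime factor of $\rho$ divides all its coordinates. The lattice $\Lambda(\mathbf x)=\mathbf Z\mathbf x+\rho\mathbf Z^k$ then has determinant $\rho^{k-1}$. Its dual is $\rho^{-1}\{\mathbf y\in\mathbf Z^k:\mathbf y\cdot\mathbf x\equiv0\ (\rho)\}$. There are at most $\rho^k/\varphi(\rho)$ such lattices.

**Lemma 2.1.** *Let $V\subset\mathbf A^m$ be a closed subvariety over $\overline{\mathbf F}_p$ of dimension at most $e$, whose components have total degree $\Delta$. For nonempty $\mathcal B\subset\mathbf F_p$ we have $|V\cap\mathcal B^m|\le\Delta|\mathcal B|^e$.*

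*Proof.* This is standard (compare [Xu, Lemma 1.7]). On a component of positive dimension, some coordinate is nonconstant. Slice by its $|\mathcal B|$ possible values, and use Bézout's theorem and induction. ∎

**Lemma 2.2.** *Let $\psi$ be a bicharacter of two abelian groups, and let $\phi',\phi$ be maps from finite sets to these groups. Let $T=\mathbf E_{a,b}\,\theta'_a\theta_b\,\psi(\phi'(a),\phi(b))$, with coefficients bounded by $1$. For every $h\ge1$,*
$$|T|^{h^2}\le\Bigl|\mathbf E_{a_1,\dots,a_h}\mathbf E_{b_1,\dots,b_h}\,\Theta'(a_1,\dots,a_h)\,\Theta(b_1,\dots,b_h)\,\psi\Bigl(\sum_i\phi'(a_i),\sum_i\phi(b_i)\Bigr)\Bigr|,$$
*where $\Theta',\Theta$ are bounded by $1$ and supported on tuples from the supports of $\theta',\theta$.*

*Proof.* By Hölder's inequality, $|T|^h\le\mathbf E_a|\theta'_a|\,|\mathbf E_b\theta_b\psi(\phi'(a),\phi(b))|^h$. Remove the absolute value with a unimodular factor depending on $a$, and expand the power. Then repeat with the roles of the variables exchanged. ∎

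Moduli with very small radical are treated by the classical method.

**Lemma 2.3.** *For every $\varepsilon>0$ there is $\delta>0$ such that (1.1) holds whenever $\operatorname{rad}(q)\le q^\delta$, $q_0\le q^\delta$ and $N\ge q^\varepsilon$.*

*Proof.* By subdividing $I$, we may assume $N\asymp q^\varepsilon$. Fix an integer $m\ge\max(2,4/\varepsilon)$, and put $\rho=\prod p^{\lceil v_p(q)/(m+1)\rceil}$. Then $q\mid\rho^{m+1}$ and $\rho\le q^{1/(m+1)+\delta}$.

Write $n=n_0+\rho q_0x$ with $(n_0,q)=1$. For small $\delta$, the variable $x$ runs over $H\gg q^{\varepsilon/2}$ consecutive integers. The roots of $y^\ell=cn$ are $y=y_0(1+\rho q_0x/n_0)^\alpha$, where $y_0^\ell=cn_0$. For fixed $n_0,y_0$, the factor $g(n)\chi(y)$ is constant, and $y/q$ is, modulo $1$, a polynomial of degree $m$ in $x$.

Since $\binom\alpha m\ne0$, the denominator $Q$ of its leading coefficient satisfies
$$q^{1/(m+1)-2m\delta}\ll Q\le\rho\le H.$$
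Weyl's inequality bounds the sum over $x$ by $H^{1+o(1)}(Q^{-1}+H^{-1}+QH^{-m})^{2^{1-m}}$, which suffices. ∎

## 3. An application to $L$-functions

We deduce Theorem 1.4 from Theorem 1.3. The latter applies to the modulus $r^2$, with some exponent $\delta\le1/4$.

By the approximate functional equation [IK, Theorem 5.3], it is enough to prove
$$|S|^2\ll Nr^{1-\delta/2+o(1)},\qquad S=\sum_n\chi(n)V(n/N),\tag{3.1}$$
for $N\le r^{7/4}$ and smooth $V$ supported in $[1,2]$ with bounded derivatives.

Put $L=r^{\delta/2}$, and let $\mathcal L$ be the set of odd primes in $[L,2L]$ not dividing $r$. By positivity,
$$|\mathcal L|^2|S|^2\le\sum_{\psi\bmod r}\Bigl|\sum_{l\in\mathcal L}\psi(l)\Bigr|^2\Bigl|\sum_n\chi\psi(n)V(n/N)\Bigr|^2\ll r|\mathcal L|N+r\sum_{l_1,l_2\in\mathcal L}|\Sigma(l_1,l_2)|,$$
where
$$\Sigma(l_1,l_2)=\sum_{\substack{l_1n_1\equiv l_2n_2\ (r)\\ l_1n_1\ne l_2n_2}}\chi(l_1n_1)\overline{\chi(l_2n_2)}\,V(n_1/N)\overline{V(n_2/N)}.$$

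As $r$ is odd, the map $1+rt\mapsto t-rt^2/2$ is an isomorphism from the group of residues $1+rt$ modulo $r^3$ onto $\mathbf Z/r^2$. Therefore $\chi(1+rt)=e_{r^2}(c(t-rt^2/2))$ for some $c$, and $(c,r)=1$ by primitivity.

Put $u=l_1n_1+l_2n_2$ and $rh=l_1n_1-l_2n_2$. Only $u$ coprime to $r$ contribute, and for these
$$\chi(l_1n_1)\overline{\chi(l_2n_2)}=\chi(u+rh)\overline{\chi(u-rh)}=e_{r^2}(2ch\bar u).$$
The conditions $2l_1\mid u+rh$ and $2l_2\mid u-rh$ have period $q_0=2l_1l_2\le r^{2\delta}$. Poisson summation in $u$ modulo $q_0r^2$ gives
$$\Sigma(l_1,l_2)=\frac{LN}{r^2}\sum_{h\ne0}\sum_{m\in\mathbf Z}g(h,m)\,S(2c\bar q_0h,m;r^2)\,W\Bigl(\frac hH,\frac mM\Bigr),\qquad H=\frac{LN}r,\quad M=\frac{q_0r^2}{LN}.$$
Here $g$ is bounded by $1$ and has period $q_0$. The function $W$ has bounded Schwartz seminorms and bounded support in its first variable.

The terms $m=0$ are Ramanujan sums, bounded by $(h,r^2)$, and contribute $O(Nr^{-1/2})$. We treat the others by partial summation and Theorem 1.3 in each quadrant. Since $HM=q_0r$, they contribute
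$$\ll LNr^{-2}\cdot r^{1-2\delta}q_0r\ll NL^3r^{-2\delta}=Nr^{-\delta/2}.$$
As $|\mathcal L|=r^{\delta/2+o(1)}$, this proves (3.1). ∎

## 4. Reduction to bilinear forms

We now state two bilinear estimates and deduce Theorems 1.2 and 1.3 from them. Their proofs are completed in Section 7.

A *frame* with parameters $(j,d,\varepsilon)$ is a triple $(q,\rho,r)$ such that:

- $(q,\ell)=1$ and $\rho\mid q\mid\rho^d$;
- $r$ is squarefree and $r\ge q^\varepsilon$;
- $v_p(\rho)=1$ and $v_p(q)=j$ for every $p\mid r$.

**Proposition 4.1.** *Let $s\ge1$. There is $\tau=\tau(s)>0$ such that, for all $1\le j\le s+1$, $d\ge1$ and $\varepsilon,\kappa>0$, the following holds with some $\delta>0$.*

*For every frame with parameters $(j,d,\varepsilon)$ and every integer $B\ge q^\kappa$, there is a set $\Xi\subset(\mathbf Z/\rho)^s$ of size $O(\rho^sr^{-\tau})$ with this property. If $X\in M_{s+1}(\mathbf Z)$ satisfies*
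$$X\equiv x\,(1,\zeta)^T(1,\xi)\pmod\rho,\qquad(x,\rho)=1,\qquad\xi,\zeta\notin\Xi,\qquad(\rho^{-s}\det X,\,r)\le r^\tau,$$
*then, for all coefficients bounded by $1$,*
$$\mathbf E_{\mathbf a,\mathbf b\in[-B,B]^s}\ \theta'_{\mathbf a}\theta_{\mathbf b}\,K\bigl((1,\mathbf a)X(1,\mathbf b)^T\bigr)\ll q^{-\delta}.$$

It is essential that $\tau$ does not depend on $\kappa$.

**Proposition 4.2.** *For every $\varepsilon>0$ there are $\eta,\delta>0$ with the following property. Let $r=r_1r_2$ be squarefree, with $v_p(q)=2$ for all $p\mid r$. Assume that*
$$q^\varepsilon\le r_1\le r_2,\qquad q\le r^{2+\eta},\qquad r^{1/2-\eta}\le M,N\le r^{1/2+\eta}.$$
*Then $\sum_{m\le M,\,n\le N}\theta'_m\theta_nK(mn)\ll MNq^{-\delta}$ for all coefficients bounded by $1$.*

### 4.1. Sums in one variable

We first prove Theorem 1.2(2). Put $s=k-1$, fix an integer $d\ge\max(k,2/\varepsilon)$, and let
$$\rho=\prod_p p^{\lceil v_p(q)/d\rceil}\le\operatorname{rad}(q)\,q^{\varepsilon/2}.$$
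For some $j\le k$, the product $r$ of the primes with $v_p(q)=j$ is at least $q^{\varepsilon/k}$. Then $(q,\rho,r)$ is a frame.

Choose $0<\eta\le\varepsilon/4$ with $(k+1)^2\eta\le\tau\varepsilon/k$. By subdividing $I$, we may assume $N^k\asymp\rho^sq^\eta$. Put
$$B=\lceil q^{\eta/(10k)}\rceil,\qquad A=\lfloor N/B^2\rfloor,\qquad W=N/B^4,\qquad\mathcal R=I\times[1,A]^s.$$
Note that $W\ge B$ and $|\mathcal R|\gg\rho^sB^{8k}$. We call a set *negligible* if it has at most $q^{o(1)}|\mathcal R|/B$ elements.

**The first shift.** Let $f=gK$ and $G(\mathbf x)=\mathbf E_{\mathbf b\in[1,B]^s}f(\mathbf x\cdot(1,\mathbf b))$. Since $I$ is almost invariant under shifts of size $sAB$,
$$\frac1N\sum_{n\in I}f(n)=\mathbf E_{\mathbf x\in\mathcal R}\,G(\mathbf x)+O(q^{o(1)}/B).$$
Moreover $G(\mathbf x)=0$ unless $\mathbf x$ is primitive modulo $\rho$.

Call a lattice $\Lambda(\mathbf x)$ *good* if it has a basis of vectors of norm at most $W$. Otherwise, $\mathbf y\cdot\mathbf x\equiv0\pmod\rho$ for some $\mathbf y\ne0$ of norm $O(\rho/W)$. We count the $\mathbf x\in\mathcal R$ for which this happens.

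- Suppose that $y_i\ne0$ for some $i\ge1$. Once the other coordinates of $\mathbf x$ and $\mathbf y$ are fixed, the nonzero integer $x_iy_i$ takes $O(N/W)$ values. This gives at most $q^{o(1)}\rho^s(N/W)^k=q^{o(1)}\rho^sB^{4k}$ vectors $\mathbf x$.
- Otherwise $x_0$ is a multiple of a divisor of $\rho$ of size $\gg W$. This happens for a proportion at most $q^{o(1)}/W$ of the vectors.

Both sets are negligible.

**The second shift.** For each good lattice $\Lambda$, fix a basis $\mathbf w_0,\dots,\mathbf w_s$ of norm at most $W$. Order it so that the coefficient $m$ of $\mathbf w_0$ in $(\rho,0,\dots,0)$ is the largest in absolute value. Then $\rho/N\le|m|\le q^{O(1)}$.

Let $\mathcal R'$ be the box $\mathcal R$ enlarged by $A$ in every direction. To a pair $(\Lambda,\mathbf x)$ with $\mathbf x\in\Lambda\cap\mathcal R'$, attach the matrix $X$ with rows $\mathbf x,\mathbf w_1,\dots,\mathbf w_s$. Since $sBW\le A$,
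$$\sum_{\mathbf x\in\Lambda\cap\mathcal R}|G(\mathbf x)|\le\sum_{\mathbf x\in\Lambda\cap\mathcal R'}T(X),\qquad T(X)=\mathbf E_{\mathbf a\in[1,B]^s}\bigl|G((1,\mathbf a)X)\bigr|.$$
Each $\Lambda$ occurs in $O(|\mathcal R|\rho^{-s})$ pairs, so there are at most $q^{o(1)}|\mathcal R|$ pairs in all. It remains to save a power of $q$ in $T(X)$ outside a negligible set of pairs.

**The determinant.** Let $\Delta$ be the coefficient of $\mathbf w_0$ in $\mathbf x$, so that $\det X=\pm\Delta\rho^s$. Fix $\Lambda$. Any two values of $\Delta$ differ by $O(NW^s\rho^{-s})$, which is at most $q^\eta$. So a divisor of $mr$ exceeding $q^\eta$ divides at most one of these values.

Each value is taken $O(|\mathcal R|\rho^{-s}/B)$ times. Indeed, the translates of the corresponding vectors by $\mathbf w_0,\dots,B\mathbf w_0$ are distinct and lie in a box comparable with $\mathcal R$. After discarding a negligible set of pairs, we therefore have
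$$(\Delta,mr)\le q^\eta.\tag{4.1}$$

**The exceptional set.** Consider a remaining pair with $T(X)\ne0$. Choose $\mathbf a^*,\mathbf b^*\in[1,B]^s$ such that $x=(1,\mathbf a^*)X(1,\mathbf b^*)^T$ is coprime to $\rho$, and define $X^*$ by
$$(1,\mathbf a)X^*(1,\mathbf b)^T=(1,\mathbf a+\mathbf a^*)X(1,\mathbf b+\mathbf b^*)^T.$$
Then $\det X^*=\det X$, and $X^*\equiv x(1,\zeta)^T(1,\xi)\pmod\rho$ for some $\xi,\zeta$.

Together with $\rho\mathbf Z^k$, the rows of $X$ generate $\Lambda=\Lambda(1-\mathbf b^*\cdot\xi,\ \xi)$, and its columns generate $\Lambda'=\Lambda(1-\mathbf a^*\cdot\zeta,\ \zeta)$. In particular, $X$ determines the pair.

We claim that the dual of $\Lambda'$ has no nonzero vector of norm less than $q^{-\eta}/N$. Otherwise, $\mathbf yX\equiv0\pmod\rho$ with $0<|\mathbf y|<q^{-\eta}\rho/N$. The last $s$ coordinates of $\mathbf yX$ are smaller than $\rho$ in absolute value, so they vanish. Thus
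$$y_0\mathbf x+y_1\mathbf w_1+\dots+y_s\mathbf w_s=t\,(\rho,0,\dots,0)$$
for an integer $t$, and hence $y_0\Delta=tm$. If $y_0=0$, then $t=0$ and $\mathbf y=0$. So $|y_0|\ge|m|/(\Delta,m)\ge q^{-\eta}\rho/N$, a contradiction.

By the claim, a cube of side $O(N)$ contains $O(q^{(k+1)\eta})$ points of $\Lambda'$. Each column of $X$ lies in a fixed cube of this size, so a given $\Lambda'$ arises from $O(q^{k(k+1)\eta})$ pairs. A given $\Lambda$ arises from $O(q^\eta)$ pairs. The number of pairs with $\xi\in\Xi$ or $\zeta\in\Xi$ is therefore
$$\ll B^s\rho^sr^{-\tau}q^{k(k+1)\eta}\ll\rho^s,$$
which is negligible.

For every other pair, (4.1) gives $(\Delta,r)\le r^\tau$. Split $\mathbf a,\mathbf b$ into classes modulo $q_0$, on which $g$ is constant, and apply Proposition 4.1 to $X^*$. We obtain $T(X)\ll q_0^{2s}q^{-\delta}$. After decreasing $\delta$, this proves case (2).

For case (1), fix a large integer $J$, and let $R_j$ be the product of the primes with $1\le v_p(q)\le j$. If $R_J<q^{1/J}$, then $\operatorname{rad}(q)\le q^{2/J}$ and Lemma 2.3 applies. Otherwise, let $j\in[k,J]$ be least with $R_j\ge q^{1/J}$. If $j=k$, case (2) applies directly. If $j>k$, then $\operatorname{rad}(q)\le q^{1/J+1/j}$, so that
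$$\operatorname{rad}(q)^{1-1/j}\le q^{1/J+k/(k+1)^2}.$$
Case (2) then applies with $(j,1/J)$ in place of $(k,\varepsilon)$. ∎

### 4.2. Sums in two variables

We prove Theorem 1.3, assuming as we may that $\varepsilon\le1/10$. We first show that, for $q$ as in the theorem and any monomial kernel,
$$\sum_{m\le M}\sum_{n\le N}g(m,n)K(mn)\ll q^{-\delta_0}(MN+q^{1/2})\qquad(q_0\le q^{\delta_0})\tag{4.2}$$
with some $\delta_0>0$.

Let $\eta\le\varepsilon$ be admissible in Proposition 4.2 for $\varepsilon/2$, and put $\eta'=\eta/40$. By symmetry and the trivial bound, we may assume $M\le N$ and $MN\ge q^{1/2-\eta'/2}$. If $\operatorname{rad}(q)\le q^{1/2-\eta'}$ or $N\ge q^{1/4+\eta'}$, then Theorem 1.2(1) with $k=2$ applies to the sum over $n$.

Otherwise, $q^{1/4-2\eta'}\le M\le N\le q^{1/4+\eta'}$. Let $r$ be the product of the primes with $v_p(q)=2$. From $\operatorname{rad}(q)\le r(q/r^2)^{1/3}$ we get $r\ge q^{1/2-3\eta'}$.

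Multiply the prime factors of $r$ in decreasing order until the product first exceeds $q^{\varepsilon/2}$. This product is at most $q^{1/2-\varepsilon}$, so its cofactor is also at least $q^{\varepsilon/2}$. Proposition 4.2 now applies, after splitting $m,n$ into classes modulo $q_0$. This proves (4.2).

By the Selberg–Kuznetsov identity, the sum in Theorem 1.3 equals
$$\sum_{t\mid q}t\sum_{m\le M/t}\ \sum_{n\le N/t}g(tm,tn)\,S(cmn,1;q/t).$$
Each $t$ contributes at most $q^{1/2+o(1)}MNt^{-3/2}$. This is sufficient for $t>q^{\delta_1}$, where $\delta_1>0$ is small.

For $t\le q^{\delta_1}$, write $q/t=q_1q_2$ with $q_1$ squarefree, $q_2$ square-full and $(q_1,q_2)=1$. Then $q_1\mid t$, so $q_2\ge q^{1-2\delta_1}$. The Kloosterman sum is the product of $q_2^{1/2}$, a monomial kernel modulo $q_2$, and a function of period $q_1$ bounded by $q_1$. If $\delta_1$ is small enough, we conclude by (4.2) for $q_2$, with $\varepsilon/2$ in place of $\varepsilon$. ∎

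## 5. Sums of jets modulo a prime

In this section and the next, we fix $s,j\ge1$ and put
$$\mathcal N=\{\nu\in\mathbf Z_{\ge0}^s:|\nu|<j\},\qquad D=|\mathcal N|=\binom{s+j-1}{s},\qquad n=s+D.$$

Let $r$ be squarefree and coprime to $\ell$, and let $\gamma$ be a unit modulo $r$. For a tuple $\underline b=(\mathbf b_1,\dots,\mathbf b_h)$ of vectors of length $s$, let $Z_{\underline b}\subset\mathbf A^s\times\mathbf G_m^h$ be the scheme of pairs $(\xi,\omega)$ with
$$\omega_i^\ell=\gamma v_i,\qquad v_i=1+\mathbf b_i\cdot\xi\qquad(1\le i\le h).$$
For every multi-index $\nu$, put
$$F_\nu=\sum_{i=1}^h\omega_i\,(\mathbf b_i/v_i)^\nu.$$
Let $\pi\colon Z_{\underline b}\to\mathbf A^n$ be the map $(\xi,(F_\nu)_{\nu\in\mathcal N})$. For $E\subset(\mathbf Z/r)^n$, let $\mathcal I(\underline b,E)$ be the number of points of $Z_{\underline b}(\mathbf Z/r)$ that $\pi$ maps into $E$.

**Proposition 5.1.** *Let $L\ge1$, and let $h$ be sufficiently large in terms of $s,j,L$. Suppose that $r=p$ is prime, that $t\ge1$, and that $E\subset\mathbf F_p^n$ has at most $t$ elements. Then there is a set $\mathcal X\subset\mathbf F_p^{sh}$ such that:*

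(a) *$\mathcal I(\underline b,E)\ll t^{1/n}p^{s-1}$ for all $\underline b\notin\mathcal X$;*

(b) *$|\mathcal X\cap\mathcal B^{sh}|\ll p^{n+1}|\mathcal B|^{sh-L}$ for all nonempty $\mathcal B\subset\mathbf F_p$.*

*Proof.* We always have $\mathcal I(\underline b,E)\le|\ell|^hp^s$. If $p$ is bounded or $nt^{1/n}\ge p$, we may thus take $\mathcal X$ empty. Assume neither holds. By linear algebra, a nonzero polynomial $Q_0(\xi,(z_\nu))$ of degree at most $nt^{1/n}<p$ vanishes on $E$.

Order the multi-indices by the graded lexicographic order $\prec$. Order the variables $z_\nu$ accordingly, and place the coordinates of $\xi$ below all of them. Let $Q_{i+1}$ be the derivative of $Q_i$ with respect to the largest variable occurring in $Q_i$. Since $\deg Q_0<p$, this sequence reaches a nonzero constant in fewer than $p$ steps.

Let $\mathcal X$ be the set of $\underline b$ for which there are an index $i$, a geometrically irreducible component $Z$ of $Z_{\underline b}$, and an $\mathbf F_p$-point $P$ on $Z$ such that
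$$Q_i\circ\pi=0\text{ on }Z,\qquad Q_{i+1}(\pi(P))\ne0,\qquad\xi(P)\ne0.\tag{5.1}$$

*Step 1: proof of (a).* Let $\underline b\notin\mathcal X$, and let $Z$ be a component. It has dimension $s$ and bounded degree. If $Q_0\circ\pi$ is nonzero on $Z$, the points to be counted are among its zeros. Otherwise there is an $i$ such that $Q_i\circ\pi$ vanishes on $Z$ and $Q_{i+1}\circ\pi$ does not. All rational points of $Z$ with $\xi\ne0$ are then zeros of $Q_{i+1}\circ\pi$.

In both cases, apart from $O(1)$ points, we are counting on a variety of dimension at most $s-1$ and degree $O(t^{1/n})$. Lemma 2.1 gives (a).

*Step 2: equations of bounded degree.* Fix $i$ and the point $\pi(P)=(\xi,z)$ in (5.1). There are at most $p^{n+1}$ choices, so it suffices to show that each accounts for $O(|\mathcal B|^{sh-L})$ tuples.

The variety $Z$ is étale over $\mathbf A^s$. Hence $Q_i$ cannot be a polynomial in $\xi$ alone, and its largest variable is some $z_\nu$. Also, the derivation $\partial=\partial/\partial\xi_1$ extends to $Z$, and
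$$\partial F_\mu=(\alpha-|\mu|)F_{\mu+\mathbf e},\qquad\mathbf e=(1,0,\dots,0).$$
As $\alpha$ is not a nonnegative integer and $p$ is large, these factors are nonzero for all bounded $\mu$.

For $1\le m\le L$, apply $\partial^m$ to $Q_i\circ\pi=0$ and evaluate at $P$. By the chain rule, we obtain an equation of degree at most $m$ in the numbers $F_\mu(P)$. Its coefficients come from derivatives of $Q_i$ at the fixed point $(\xi,z)$, so they do not depend on $\underline b$.

In this equation, $F_{\nu+m\mathbf e}(P)$ occurs only linearly, and its coefficient is a nonzero multiple of $Q_{i+1}(\xi,z)$. Every other index that occurs precedes $\nu+m\mathbf e$.

Put $L'=j-1+L$ and $D'=\binom{s+L'}s$. These $L$ triangular equations place $(F_\mu(P))_{|\mu|\le L'}$ in a fixed variety $V\subset\mathbf A^{D'}$, of codimension $L$ and bounded degree.

*Step 3: counting the tuples.* Keep $\xi\ne0$ fixed, and let $Y$ be the variety of pairs $(\underline b,\omega)$ with $\omega_i^\ell=\gamma v_i$. It is étale over $\mathbf A^{sh}$. Let $\Phi=(F_\mu)_{|\mu|\le L'}\colon Y\to\mathbf A^{D'}$.

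The points of $\Phi^{-1}(V)$ where $d\Phi$ is surjective lie on components of dimension $sh-L$. The total degree of these components, and of their projections to $\mathbf A^{sh}$, is bounded. By Lemma 2.1, they account for $O(|\mathcal B|^{sh-L})$ tuples.

Suppose now that $d\Phi$ is not surjective at $(\underline b,\omega)$. Then some nontrivial combination
$$\sum_\mu c_\mu F_\mu=\sum_i\omega_iv_i^{-L'}f(\mathbf b_i)$$
has zero differential there. Here $f(\mathbf b)=\sum_\mu c_\mu\mathbf b^\mu v^{L'-|\mu|}$, with $v=1+\mathbf b\cdot\xi$. This polynomial is nonzero because $\mathbf b\mapsto\mathbf b/v$ is birational. Thus every $\mathbf b_i$ is a zero of
$$v\nabla f+(\alpha-L')f\,\xi.$$
This vector of polynomials is nonzero. Indeed, if $f=v^mf_1$ with $v\nmid f_1$, it equals $v^m\bigl(v\nabla f_1+(\alpha-L'+m)f_1\xi\bigr)$, and the second factor is not divisible by $v$.

So the vectors $(\mathbf b_i^\mu)_{|\mu|\le L'}$ span a proper subspace, which is spanned by $D'-1$ of them. Choose these indices and the corresponding $\mathbf b_i$. All the other $\mathbf b_i$ then lie on one fixed hypersurface of degree at most $L'$. This leaves $O(|\mathcal B|^{sh-(h-D'+1)})$ tuples, which suffices for $h\ge L+D'$. ∎

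## 6. Sums of jets modulo a squarefree integer

**Proposition 6.1.** *Let $0<\sigma\le1$ and $\kappa,C>0$, and let $h$ be sufficiently large. If $B\ge r^\kappa$ and $|E|\le r^{n-\sigma}$, then*
$$\mathcal I(\underline b,E)\ll r^{s-\sigma/(3n)}$$
*for all but a proportion $O(r^{-C})$ of the tuples $\underline b\in[-B,B]^{sh}$.*

*Proof.* Write $r=p_1\cdots p_m$. For $z\in E$, let $N_i(z)$ be the number of elements of $E$ congruent to $z$ modulo $p_1\cdots p_i$. Let $t_i(z)$ be the least power of $2$ that is at least $\min(N_{i-1}(z)/N_i(z),\,p_i^n)$. Then $\prod_it_i(z)\le2^m|E|$.

Let $E_i(z)$ be the set of residues modulo $p_i$ of those $z'\in E$ with $z'\equiv z\pmod{p_1\cdots p_{i-1}}$ and $t_i(z')=t_i(z)$. It has at most $t_i(z)$ elements. Proposition 5.1 attaches to it a set $\mathcal X_i(z)$, which depends only on $t_i(z)$ and on $z$ modulo $p_1\cdots p_{i-1}$. Call $p_i$ *exceptional* for $(\underline b,z)$ if $\underline b\bmod p_i$ lies in $\mathcal X_i(z)$.

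Fix $z$ and a divisor $r'\ge r^{\sigma/(2n)}$ of $r$. Put $B_0=\min(r^\kappa,r^{\sigma/(2n)})^{1/2}$. We claim that all prime factors of $r'$ are exceptional for only a proportion $O(r^{n+2}B_0^{-L})$ of the tuples.

- If $r'$ has a prime factor $p\ge B_0$, apply (b) with $\mathcal B$ the image of $[-B,B]$ in $\mathbf F_p$.
- If not, $r'$ has a divisor between $B_0$ and $B_0^2\le B$. Apply (b) with $\mathcal B=\mathbf F_p$ at each of its prime factors, and use the Chinese remainder theorem.

Take $L$ large and sum over $z$ and $r'$. Outside a proportion $O(r^{-C})$ of the tuples, the exceptional primes then have product less than $r^{\sigma/(2n)}$ for every $z\in E$.

Fix such a tuple. Sort the points counted by $\mathcal I(\underline b,E)$ according to the sequence $(t_i)$ and the set of exceptional primes of their image. There are $\prod_iO(\log p_i)=r^{o(1)}$ classes.

Within a class, choose the point successively modulo $p_1,p_2,\dots$. At step $i$, the set $E_i$ is already determined. By (a), there are $O(t_i^{1/n}p_i^{s-1})$ choices if $p_i$ is not exceptional, and there are $O(p_i^s)$ in any case. Hence
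$$\mathcal I(\underline b,E)\le r^{o(1)}|E|^{1/n}r^{s-1}r^{\sigma/(2n)}\le r^{s-\sigma/(2n)+o(1)}.\qquad∎$$

Since $C$ is arbitrary, we may also prescribe the jets at the other primes of $q$. Let $(q,\rho,r)$ be a frame, and let $\xi\in(\mathbf Z/\rho)^s$ and $\gamma\in\Gamma$. Let $\tilde\xi\in R^s$ be the lift whose $p$-component is the least nonnegative residue of $\xi$ modulo $p^{v_p(\rho)}$.

Put $v=1+\mathbf b\cdot\tilde\xi$, and call $\mathbf b$ *admissible* if $\gamma v$ is the $\ell$-th power of a unit of $R$. For tuples of admissible vectors, define
$$\phi_\nu(\mathbf b)=(\gamma v)^\alpha(\mathbf b/v)^\nu,\qquad F_\nu=\sum_{i=1}^h\phi_\nu(\mathbf b_i),$$
$$w=(F_\nu)_{|\nu|<d}\bmod q/r^j,\qquad z=(F_\nu)_{\nu\in\mathcal N}\bmod r.$$
Let $\mu(w,z)$ be the proportion of tuples in $[-B,B]^{sh}$ that are admissible and have these values, and let $\mu(w)=\sum_z\mu(w,z)$. An admissible tuple is *heavy* if
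$$\mu(w,z)>r^{\sigma-D}\mu(w).\tag{6.1}$$

**Corollary 6.2.** *Put $\tau_0=\sigma/(10n)$. Let $B\ge q^\kappa$, and let $h$ be sufficiently large in terms of the fixed parameters. There is a set $\Xi\subset(\mathbf Z/\rho)^s$ of density $O(r^{-\tau_0})$ such that, for all $\xi\notin\Xi$ and all $\gamma\in\Gamma$, the proportion of heavy tuples is at most $r^{-\tau_0}$.*

*Proof.* Fix $\gamma$ and the class of $\xi$ modulo $\rho/r$. The value $w$ of a tuple does not depend on $\xi$ modulo $r$. For each $w$, let $E_w$ be the set of pairs $(\xi\bmod r,\,z)$ satisfying (6.1). Then $|E_w|\le r^{n-\sigma}$.

There are at most $r^{d^s/\varepsilon}$ values of $w$. Apply Proposition 6.1 to all the sets $E_w$, with $C=d^s/\varepsilon+1$. Apart from a proportion $O(1/r)$, every tuple is then heavy for only $O(r^{s-3\tau_0})$ classes $\xi$ modulo $r$.

So the proportion of heavy tuples is $O(r^{-3\tau_0})$ on average over $\xi$. We conclude by Markov's inequality and the bound $|\Gamma|=r^{o(1)}$. ∎

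## 7. Conclusion of the proof

*Proof of Proposition 4.1.* Take $\sigma=1/4$, and let $h$ and $\Xi$ be given by Corollary 6.2. Choose $\tau$ so that $\tau\le\min(\tau_0,1/(16jD))$ for each $j\le s+1$.

Over $R$, write $X=x\bigl((1,\tilde\zeta)^T(1,\tilde\xi)+\rho X_1\bigr)$. Put $u=1+\mathbf a\cdot\tilde\zeta$ and $v=1+\mathbf b\cdot\tilde\xi$. The kernel vanishes unless $u$ and $v$ are units. In that case,
$$(1,\mathbf a)X(1,\mathbf b)^T=xuv\bigl(1+\rho\,t(\mathbf a/u,\mathbf b/v)\bigr),\qquad t(\mathbf y',\mathbf y)=(1-\mathbf y'\cdot\tilde\zeta,\ \mathbf y')\,X_1\,(1-\mathbf y\cdot\tilde\xi,\ \mathbf y)^T.$$
The polynomial $t$ is affine in each argument. Let $\mathbf y'Y\mathbf y^T$ be its bilinear part.

Subtract the multiples $\tilde\zeta_i$ of the first row of $X$ from the other rows, and likewise the multiples $\tilde\xi_i$ of the first column. This transforms $X/x$ into $\left(\begin{smallmatrix}1+\rho*&\rho*\\ \rho*&\rho Y\end{smallmatrix}\right)$. Hence
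$$\rho^{-s}\det X\equiv x^{s+1}\det Y\pmod\rho.\tag{7.1}$$

Let $M_{\nu'\nu}$ be the coefficient of $\mathbf y'^{\nu'}\mathbf y^\nu$ in $\sum_{i<d}\binom\alpha i\rho^it^i$. By (2.1), it is enough to bound $q^{o(1)}$ averages of the form
$$T=\mathbf E_{\mathbf a,\mathbf b}\ \theta'_{\mathbf a}\theta_{\mathbf b}\,e_q\Bigl(\lambda\sum_{|\nu'|,|\nu|<d}M_{\nu'\nu}\,\phi'_{\nu'}(\mathbf a)\,\phi_\nu(\mathbf b)\Bigr).$$
Here $\lambda$ is a unit, $\phi'$ and $\phi$ are attached to $(\zeta,\gamma')$ and $(\xi,\gamma)$, and the coefficients are supported on admissible vectors.

We now compute the size of this pairing modulo $r^j$. The entry $M_{\nu'\nu}$ is divisible by $\rho^{\max(|\nu'|,|\nu|)}$. So only the $D\times D$ matrix $M$ indexed by $\mathcal N$ matters modulo $r^j$. Moreover $M=M'\operatorname{diag}(\rho^{|\nu|})$, where $M'$ is block triangular modulo $\rho$. Its diagonal blocks are the coefficient matrices of $\binom\alpha i(\mathbf y'Y\mathbf y^T)^i$ for $i<j$.

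Up to multinomial factors and the scalar $\binom\alpha i$, these blocks are symmetric powers of $Y$. They are therefore invertible modulo every sufficiently large prime not dividing $\det Y$. By (7.1), we can write $r=r_0r_1$ with $r_0\ll r^\tau$, so that $M$ has elementary divisors $p^{|\nu|}$, $\nu\in\mathcal N$, at every $p\mid r_1$.

It follows that the left and right kernels of $M$ on $(\mathbf Z/r_1^j)^D$ consist of multiples of $r_1$. The two quotients are in perfect duality and have order $r_1^e$, where
$$e=\sum_{\nu\in\mathcal N}(j-|\nu|)=\binom{s+j}{s+1}=\frac{s+j}{s+1}\,D.$$
Since $j\le s+1$, we have $e<2D$, and so $e\le2D-1$.

Apply Lemma 2.2 to $T$, and remove the heavy tuples on both sides at a cost $O(r^{-\tau_0})$. On each side, fix $w$ and the residue of $(F_\nu)_{\nu\in\mathcal N}$ modulo $r_0^j$. Up to a constant factor, the exponential is now the above duality.

An element of the quotient determines $z$. So the weight induced on the quotient has supremum at most $r^{1/4-D}\mu(w)$ and $\ell^1$-norm at most $\mu(w)$, and likewise on the other side. By Cauchy's inequality and Plancherel's formula, this part of the average is at most
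$$r^{e/2}\,r^{1/4-D}\mu(w)\mu'(w')\le r^{-1/4}\mu(w)\mu'(w').$$
Summing over the fixed data gives
$$|T|^{h^2}\ll r^{-\tau_0}+r_0^{2jD}r^{-1/4}\ll r^{-\tau}.$$
As $r\ge q^\varepsilon$, the proposition follows. ∎

*Proof of Proposition 4.2.* Take $s=1$ and $j=d=2$, so that $D=2$. Put
$$\sigma=\min(1/24,\varepsilon/20),\qquad\tau=\varepsilon\sigma/30,\qquad\eta=\tau/20,\qquad B=\lceil r^\eta\rceil.$$
We apply Corollary 6.2, with the same $h$, to the frames $(r_1^2,r_1,r_1)$ and $(r^2,r,r_2)$. For both, the exceptional densities and the proportions of heavy tuples are $O(r^{-\tau})$.

For $\xi\in R$ and $\gamma\in\Gamma$, put $F=\sum_{i\le h}(\gamma(1+b_i\xi))^\alpha$ on the tuples in $[-B,B]^h$ where this is defined.

**Claim.** Suppose that $\xi$ avoids a certain set of classes modulo $r_1^2$ and a certain set of classes modulo $r$, each of density $O(r^{-\tau})$. Then, for each $\gamma$, after removing a proportion $O(r^{-\tau})$ of the tuples, $F$ takes each value modulo $q$ with proportion at most $r_2^{\sigma-1}r_1^{-5/4}$.

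To prove this, fix a class $\xi$ modulo $r_1$ that is not exceptional for the first frame, and fix $\gamma$. Let $\mathcal T$ be the set of admissible tuples that are not heavy for that frame. On $\mathcal T$, each value of $(F_0,F_1)$ modulo $r_1$ has proportion at most $r_1^{\sigma-2}$. If $\xi\equiv\tilde\xi+r_1y\pmod{r_1^2}$, then
$$F\equiv f_y:=F_0+\alpha r_1yF_1\pmod{r_1^2}.$$

Call a residue modulo $r_1^2$ *popular for $y$* if $f_y$ takes it on $\mathcal T$ with proportion greater than $r_1^{-5/4}$. Each class modulo $r_1$ contains at most $r_1^{1/4+\sigma}$ such residues. Let $\Omega_y\subset\mathcal T$ be the set of tuples where $f_y$ is popular.

Suppose that $(y-y',r_1)\le r_1^{1/8}$. The pair $(f_y,f_{y'})$ then determines $(F_0,F_1)$ modulo $r_1$ up to $r_1^{1/8}$ choices. Since $f_y\equiv f_{y'}\pmod{r_1}$, the set $\Omega_y\cap\Omega_{y'}$ has proportion at most
$$r_1\cdot r_1^{1/2+2\sigma}\cdot r_1^{1/8}\cdot r_1^{\sigma-2}\le r_1^{-1/4}.$$

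Call $y$ *bad* if $\Omega_y$ has proportion greater than $r_1^{-1/20}$. By inclusion–exclusion, a family of bad values with $(y-y',r_1)\le r_1^{1/8}$ for all distinct members has fewer than $2r_1^{1/20}$ elements. Take a maximal family. Every bad $y$ is congruent to one of its members modulo a divisor of $r_1$ exceeding $r_1^{1/8}$. So the bad values, for all $\gamma$ together, have density at most $r_1^{1/20-1/8+o(1)}\ll r^{-\tau}$.

Now assume that $y$ is not bad and that $\xi$ modulo $r$ is not exceptional for the second frame. Keep the tuples in $\mathcal T\setminus\Omega_y$ that are not heavy for that frame. For it, $w$ is the pair $(F_0,F_1)$ modulo $r_1^2$, which determines $f_y$ and membership of $\mathcal T\setminus\Omega_y$.

The values $w$ of the kept tuples with a given $f_y$ thus satisfy $\sum\mu(w)\le r_1^{-5/4}$. Fixing $F\equiv F_0\pmod{r_2}$ leaves $r_2$ values of $z$, each of proportion at most $r_2^{\sigma-2}\mu(w)$. This proves the claim.

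We next cut the sum into short progressions. With $A=\lfloor N/B\rfloor$, any function $\psi$ supported in $[1,N]$ satisfies
$$\sum_n\psi(n)=\frac1A\sum_{1\le x_1\le A}\ \sum_{|x_0|\le N}\mathbf E_{b\in[1,B]}\,\psi(x_0+bx_1).$$
In our sum, a progression contributes only if it contains some $x\in[1,N]$ coprime to $q$. Its terms are then of the form $x(1+b\xi)$, with $\xi=x_1/x$ and $|b|\le B$. Each pair $(x,x_1)$ arises from at most $B$ progressions.

Put $H=r^{1/2+\eta}$, and let $r'$ be $r$ or $r_1^2$, so that $r'\le H^2$. By the divisor bound, the congruence $x_1x'\equiv x_1'x\pmod{r'}$ has at most $H^{4+o(1)}/r'$ solutions in $[1,H]^4$. By Cauchy's inequality, at most $H^{2+o(1)}r^{-\tau/2}$ pairs $(x,x_1)$ give a value $\xi$ excluded in the claim.

These pairs account for a proportion at most $r^{6\eta-\tau/2+o(1)}\ll r^{-\eta}$ of the progressions, and we bound their contribution trivially. We treat the variable $m$ in the same way.

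For two remaining progressions, (2.1) leaves $q^{o(1)}$ averages
$$T=\mathbf E_{a,b}\ \theta'_a\theta_b\,e_q\bigl(\lambda\,(\gamma'(1+a\zeta))^\alpha(\gamma(1+b\xi))^\alpha\bigr).$$
Lemma 2.2, the claim and Plancherel's formula on $\mathbf Z/q$ give
$$|T|^{h^2}\ll r^{-\tau}+q^{1/2}r_2^{\sigma-1}r_1^{-5/4}\le r^{-\tau}+r^{\eta/2+\sigma}r_1^{-1/4}\ll r^{-\tau}.$$
This proves Proposition 4.2, and with it Theorems 1.3 and 1.4. ∎

## References

[BG] J. Bourgain and M. Z. Garaev, *Kloosterman sums in residue rings*, Acta Arith. 164 (2014).

[Bu] D. A. Burgess, *On character sums and L-series, II*, Proc. London Math. Soc. 13 (1963).

[Ca] J. W. S. Cassels, *An introduction to the geometry of numbers*, Springer, 1959.

[CGZ] T. Cochrane, A. Granville and J. Zheng, *Mixed incomplete character sums of rational functions with smooth moduli*, arXiv:2601.10927.

[Dv] Z. Dvir, *On the size of Kakeya sets in finite fields*, J. Amer. Math. Soc. 22 (2009).

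[ESZ] J. Ellenberg, J. Solymosi and J. Zahl, *New bounds on curve tangencies and orthogonalities*, Discrete Analysis (2016).

[FM] É. Fouvry and Ph. Michel, *Sur certaines sommes d'exponentielles sur les nombres premiers*, Ann. Sci. École Norm. Sup. 31 (1998).

[FI] J. Friedlander and H. Iwaniec, *Incomplete Kloosterman sums and a divisor problem*, Ann. of Math. 121 (1985).

[HB1] D. R. Heath-Brown, *Hybrid bounds for Dirichlet L-functions*, Invent. Math. 47 (1978).

[HB2] D. R. Heath-Brown, *The largest prime factor of $X^3+2$*, Proc. London Math. Soc. 82 (2001).

[Ho] C. Hooley, *On the greatest prime factor of a cubic polynomial*, J. Reine Angew. Math. 303/304 (1978).

[Ir] A. J. Irving, *Estimates for character sums and Dirichlet L-functions to smooth moduli*, Int. Math. Res. Not. (2016).

[IK] H. Iwaniec and E. Kowalski, *Analytic number theory*, Amer. Math. Soc., 2004.

[Ka] A. A. Karatsuba, *Analogues of Kloosterman sums*, Izv. Math. 59 (1995).

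[Kop] S. Kopparty, *List-decoding multiplicity codes*, Theory of Computing 11 (2015).

[Kor] M. A. Korolev, *Short Kloosterman sums to powerful modulus*, Dokl. Math. 94 (2016).

[KMS] E. Kowalski, Ph. Michel and W. Sawin, *Stratification and averaging for exponential sums: bilinear forms with generalized Kloosterman sums*, Ann. Sc. Norm. Super. Pisa 21 (2020).

[Mi] D. Milićević, *Sub-Weyl subconvexity for Dirichlet L-functions to prime power moduli*, Compos. Math. 152 (2016).

[PY] I. Petrow and M. Young, *The fourth moment of Dirichlet L-functions along a coset and the Weyl bound*, Duke Math. J. 172 (2023).

[Po] A. G. Postnikov, *On the sum of characters with respect to a modulus equal to a power of a prime number*, Izv. Akad. Nauk SSSR Ser. Mat. 19 (1955).

[Xu] J. Xu, *Stratification for multiplicative character sums*, Int. Math. Res. Not. (2020).
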